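\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ind}{ind}

\title[Summability and completeness in quotients of direct sums]{Summability and completeness in quotients of direct sums: Grothendieck's problem on (LF)-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
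An {\em (LF)-space\/} is a Hausdorff quotient of a locally convex direct sum of countably many Fr\'echet spaces. It is called an {\em (LB)-space\/} if the summands are Banach spaces, and {\em regular\/} if $\sum t_nx_n$ converges whenever $(x_n)$ is bounded and $(t_n)\in\ell_1$. We construct: (1) a reflexive, and hence quasi-complete, (LF)-space which is not complete; (2) a sequentially complete (LB)-space which is not complete and whose completion is not bornological; (3) a regular (LB)-space which is not sequentially complete; (4) a complete (LB)-space $X$ such that $C(K,X)$ is not bornological for any infinite compact space $K$. This solves in the negative Grothendieck's problem of whether regular (LF)-spaces are complete, the problem of whether completions of (LB)-spaces are (LB)-spaces, and a problem of Bierstedt and Schmets. The integer points of the first example answer a question of Dikranjan, Shakhmatov and Sp\v{e}v\'ak.
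\end{abstract}

\maketitle

We write $\N=\{1,2,\dots\}$. Let $E_1\subseteq E_2\subseteq\cdots$ be Fr\'echet spaces with continuous inclusions. By $E=\ind E_n$ we mean their union with the finest locally convex topology for which all inclusions $E_n\to E$ are continuous. Thus a seminorm on $E$ is continuous precisely when it is continuous on every {\em step\/} $E_n$. If this topology is Hausdorff, then $E$ is an {\em (LF)-space\/}, and it is an {\em (LB)-space\/} when the steps are Banach spaces. Addition of coordinates represents $E$ as a quotient of the direct sum $\bigoplus_n E_n$ with the box topology. The space $E$ is {\em regular\/} if each of its bounded sets is contained and bounded in some step.

A locally convex space is {\em quasi-complete\/} if its bounded Cauchy nets converge, and {\em bornological\/} if every seminorm which is bounded on bounded sets is continuous. Every (LF)-space is bornological and barrelled. For a compact Hausdorff space $K$, the space $C(K,X)$ of continuous maps from $K$ to a locally convex space $X$ carries the topology of uniform convergence. A topological group is {\em linear\/} if its open subgroups form a base at $0$.

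{\bf Throughout, groups are abelian and vector spaces are real.\/}

\section{Introduction}

Dikranjan, Shakhmatov and Sp\v{e}v\'ak \cite{DSS} call a subset $A$ of a topological group {\em absolutely Cauchy summable\/} if each neighbourhood of $0$ contains the subgroup generated by a cofinite part of $A$. They call it {\em absolutely summable\/} if the family $(z_aa)_{a\in A}$ is summable for all integers $z_a$. In their theory the first notion detects direct sums and the second detects direct products. Completeness allows one to pass from the first to the second \cite[Proposition 6.5]{DSS}, and they ask whether, for linear groups, this passage is equivalent to completeness \cite[Question 6.6]{DSS}. This is an instance of a much older question.

\begin{question}\label{main:question}
When can the completeness of a topological group or vector space be recognized by the convergence of sums?
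\end{question}

For metrizable groups this is always possible. For groups without non-trivial convergent sequences there are no sums to test. The first substantial case is that of quotients of countable direct sums of complete metrizable groups, which in the locally convex setting means (LF)-spaces. For these one has
\begin{equation}\label{chain}
\text{complete}\ \Longrightarrow\ \text{quasi-complete}\ \Longrightarrow\ \text{sequentially complete}\ \Longrightarrow\ \text{regular},
\end{equation}
and regularity is equivalent to the convergence of $\sum t_nx_n$ for all bounded sequences $(x_n)$ and all multipliers $(t_n)\in\ell_1$; see \cite{Bie,PB}. In this class Question \ref{main:question} becomes the following problem, which goes back to Grothendieck \cite{Gro}.

\begin{problem}\label{Gro:problem}
Is every regular (LF)-space complete? Is this so for (LB)-spaces? Is at least every quasi-complete (LF)-space complete?
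\end{problem}

Two further problems traditionally accompany it; see \cite{Bie,BB,Schm}. The second is due to Bierstedt and Schmets.

\begin{problem}\label{completion:problem}
\begin{itemize}
\item[(i)] Is the completion of an (LB)-space again an (LB)-space?
\item[(ii)] Is $C(K,X)$ bornological for every compact space $K$ and every (LB)-space $X$?
\end{itemize}
\end{problem}

K\"othe's classical incomplete (LB)-space \cite[\S31.6]{Kot} is not regular, and K\=omura's incomplete Montel space \cite{Kom} is not an (LF)-space. In the positive direction, Mujica \cite{Muj} proved that an (LB)-space is complete if the unit balls of its steps are compact in one Hausdorff locally convex topology. Regularity implies completeness for inductive limits of K\"othe echelon spaces of order one, by Vogt \cite{Vog}, and of Fr\'echet--Montel spaces, by Wengenroth \cite{Wen}. Special cases of Problem \ref{completion:problem}~(ii) were settled affirmatively by Dierolf and Doma\'nski \cite{DD} and by Frerick and Wengenroth \cite{FW}.

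We show that all parts of Problems \ref{Gro:problem} and \ref{completion:problem} have negative answers. We are not aware of an earlier counterexample to any of them.

In Section \ref{sec:planes} we define an inductive limit $Y$ of spaces of vector sequences, in two versions, one with Fr\'echet steps and one with Banach steps. In Section \ref{sec:flows} we read the coordinates as edges of a network and consider the space $E\subseteq Y$ of circulations. In each step some cut separates the source from the sink in a continuous way, so $E$ meets each step in a closed subspace. In the inductive limit, however, the paths from the source to the sink tend to zero. This produces a divergent Cauchy net in $E$ (Theorem \ref{incomplete}).

Section \ref{sec:LF} contains our main result: the first version of $E$ is a {\em reflexive (LF)-space which is not complete\/} (Theorem \ref{main:LF}). In Section \ref{sec:LB} we prove that the second version is a {\em sequentially complete (LB)-space which is not complete\/}, and that its completion is not bornological (Theorem \ref{main:LB}). In Section \ref{sec:CK} a related construction solves the problem of Bierstedt and Schmets (Theorem \ref{main:CK}) and gives a regular (LB)-space which is not sequentially complete. Consequently, no arrow in \eqref{chain} can be reversed. In Section \ref{sec:groups} we return to groups and answer \cite[Question 6.6]{DSS} by a quotient of a countable direct sum of Polish linear groups (Theorem \ref{main:group}).

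Several ingredients are classical. Our weights follow the pattern of the K\"othe--Grothendieck non-distinguished space \cite[\S31.7]{Kot}, and our net runs along the filter of Arens \cite{Are}. Non-closed subspaces which meet every step in a closed set are well known, see for instance \cite{Smo}, and they correspond to non-Hausdorff inductive limits such as those of Makarov \cite{Mak}. What has to be added is a way of making the approximating net Cauchy in the inductive topology of the subspace itself, without creating new bounded sets. This is achieved by the identity \eqref{three:terms}.

Apart from elementary material, the proofs use only the following two facts; see \cite[\S29.5]{Kot} for the first and \cite[Chapter IV, \S5]{Scha} for the second.

\begin{fact}\label{fact:DF}
Every bounded subset of an (LB)-space lies in the closure of a bounded subset of some step. A quasi-complete (LB)-space is complete.
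\end{fact}

\begin{fact}\label{fact:reflexive}
A Hausdorff locally convex space whose bounded sets are relatively weakly compact is quasi-complete, and it is reflexive if it is also barrelled. In a closed subspace of a product of Hilbert spaces, all bounded sets are relatively weakly compact.
\end{fact}

\section{Two inductive limits built from planes}\label{sec:planes}

\begin{definition}
The elements of $\Lambda=\{(k,j)\in\N^2:k<j\}$ are called {\em vertices\/}. A {\em link\/} is a triple $b=(\lambda,\mu,m)$, where $m\in\N$ and $\lambda=(k,j)$, $\mu=(k',j')$ are distinct vertices with $\max(k,k')<\min(j,j')$. For such a link we put
$$
k_b=\min(k,k'),\qquad l_b=\max(k,k'),\qquad j_b=\min(j,j'),\qquad m_b=m.
$$
For a vertex $b=(k,j)$ we put $k_b=l_b=k$, $j_b=j$ and $m_b=0$. We denote by $L$ the set of links, and call the elements of the countable set $B=\Lambda\cup L$ {\em blocks\/}. Note that $k_b\le l_b<j_b$ for every block $b$.
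\end{definition}

To each block $b$ we attach a plane $P_b$ with a basis $u_b,v_b$. The coordinate forms of this basis are denoted by $\xi$ and $\eta$, so that $y=\xi(y)u_b+\eta(y)v_b$ for $y\in P_b$. When $b$ is a link, we also put $e_b=v_b-u_b$. Each $P_b$ is regarded as a subspace of the product $P=\prod_{b\in B}P_b$, whose elements are written as $x=(x_b)$.

\begin{definition}
The vectors $u_b$, $v_b$ and (for links) $e_b$ are the {\em atoms\/} of the block $b$. Each atom has a {\em level\/} and a {\em rank\/}:
$$
\begin{array}{c|ccc}
\text{atom}&u_b&v_b&e_b\\ \hline
\text{level}&1&l_b&j_b\\
\text{rank}&k_b&j_b&m_b
\end{array}
$$
For $n,i\in\N$, an atom is {\em $(n,i)$-small\/} if its level is at most $n$ and its rank is greater than $i$.
\end{definition}

A non-negative function $w$ on the atoms determines on each plane $P_b$ the seminorm
$$
|y|_w=\inf\Bigl\{\sum_a|t_a|\,w(a): y=\sum_at_aa\Bigr\},
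$$
where $a$ runs over the atoms of $b$. If $T$ is a linear map from $P_b$ to a normed space, then clearly
\begin{equation}\label{on:atoms}
\|Ta\|\le Mw(a)\text{ for all atoms $a$ of $b$}\quad\Longrightarrow\quad\|Ty\|\le M|y|_w\text{ for all }y\in P_b.
\end{equation}

\begin{definition}\label{def:cases}
We define seminorms $|\cdot|_{n,i}$ on the planes, and the size $\nu(s)\in[0,\infty]$ of a family $s=(s_b)_{b\in B}$ of non-negative numbers, in two ways.
\begin{itemize}
\item[(F)] Let $|\cdot|_{n,i}=|\cdot|_w$, where $w(a)=0$ if $a$ is $(n,i)$-small and $w(a)=1$ otherwise. Fix numbers $H_b\ge1$ with $\sum_bH_b^{-2}\le1$, and let $\nu(s)=(\sum_bH_b^2s_b^2)^{1/2}$.
\item[(B)] Let $w_n(a)$ be the reciprocal of the rank of $a$ if the level of $a$ is at most $n$, and let $w_n(a)=1$ otherwise. Let $|\cdot|_{n,i}=i\,|\cdot|_{w_n}$ and $\nu(s)=\sum_bs_b$.
\end{itemize}
In both cases we put
$$
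p_{n,i}(x)=\nu\bigl((|x_b|_{n,i})_{b\in B}\bigr),\qquad Y_n=\{x\in P:p_{n,i}(x)<\infty\text{ for all }i\in\N\},
$$
and give $Y_n$ the topology of the seminorms $p_{n,i}$, $i\in\N$. In case (B) they are all multiples of the norm $\|x\|_n=\sum_b|x_b|_{w_n}$.
\end{definition}

{\bf Until the end of Section \ref{sec:flows}, everything applies to both cases.\/}

The functions $p_{n,i}$ increase with $i$, decrease with $n$, and are lower semicontinuous on $P$. For fixed $b$ and $n$, the seminorm $|\cdot|_{n,i}$ is a norm on $P_b$ when $i$ is large, so the inclusion $Y_n\to P$ is continuous. Hence a Cauchy sequence in $Y_n$ converges in $P$, and then also in $Y_n$ by lower semicontinuity. Therefore
$$
Y=\ind Y_n
$$
is an (LF)-space, and in case (B) it is an (LB)-space.

\begin{lemma}\label{basic}
Let $n\in\N$.
\begin{itemize}
\item[(i)] Each neighbourhood of $0$ in $Y_n$ contains all $(n,i)$-small atoms for some $i$.
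\item[(ii)] Let $\varphi$ be a linear form on $P_b$ which has modulus at most $1$ on the atoms of $b$ and vanishes on those that are $(n,i)$-small. Then $|\varphi(y)|\le|y|_{n,i}$ for all $y\in P_b$.
\item[(iii)] $\sum_b|x_b|_{n,i}\le p_{n,i}(x)$ for all $x\in P$ and $i\in\N$.
\end{itemize}
\end{lemma}

\begin{proof}
An $(n,i)$-small atom $a$ satisfies $p_{n,i}(a)=0$ in case (F) and $\|a\|_n<1/i$ in case (B). This gives (i). Item (ii) follows from \eqref{on:atoms}; in case (B) one uses that $iw_n(a)\ge1$ if $a$ is not $(n,i)$-small. Item (iii) is the Cauchy--Schwarz inequality in case (F) and an equality in case (B).
\end{proof}

We now describe the only tool that we need for estimating bounded sets and null sequences. Let $\theta$ be one of the forms $\xi$, $\eta$, $\xi+\eta$. Each of them has modulus at most $1$ on all atoms. For $C\subseteq B$ and $x\in P$ put
$$
\nu_{\theta,C}(x)=\nu\bigl((1_C(b)\,|\theta(x_b)|)_{b\in B}\bigr)\in[0,\infty].
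$$

\begin{definition}
A decreasing sequence $(C_t)_{t\in\N}$ of subsets of $B$ is {\em admissible for $\theta$\/} if for every $n\in\N$ there are $t,i\in\N$ such that $\theta$ vanishes on all $(n,i)$-small atoms of the blocks in $C_t$.
\end{definition}

\begin{example}\label{admissible}
Fix $i\in\N$. The following sequences are admissible. In (a) and (b) one takes $t=n$.
\begin{itemize}
\item[(a)] $C_t=\{b:l_b>t\}$, for $\eta$. Indeed, $\eta(u_b)=0$, and the other atoms have level greater than $t$.
\item[(b)] $C_t=\{b:k_b\le i,\ j_b>t\}$, for $\xi$. Indeed, $\xi(v_b)=0$, the rank of $u_b$ is at most $i$, and the level of $e_b$ is greater than $t$.
\item[(c)] The constant sequence $C_t=\{b:j_b\le i\}$, for $\xi+\eta$. Indeed, $(\xi+\eta)(e_b)=0$, and the other atoms have rank at most $i$.
\item[(d)] The constant sequence $C_t=\{b:j_b\le i,\ m_b\le i\}$, for $\xi$. Here all atoms have rank at most $i$.
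\end{itemize}
\end{example}

\begin{lemma}\label{hump}
Let $(C_t)$ be admissible for $\theta$.
\begin{itemize}
\item[(i)] If $A\subseteq Y$ is bounded, then $\nu_{\theta,C_t}$ is bounded on $A$ for some $t$.
\item[(ii)] If $(x^r)$ is a null sequence in $Y$, then $\lim_t\limsup_r\nu_{\theta,C_t}(x^r)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
For any finite sets $D_t\subseteq C_t$, the function $\sigma=\sup_t\nu_{\theta,D_t}$ is a continuous seminorm on $Y$. Indeed, given $n$, admissibility and Lemma \ref{basic}~(ii) provide an $i$ such that $\nu_{\theta,D_t}\le p_{n,i}$ for all large $t$. Each of the finitely many remaining seminorms involves only finitely many coordinates. So $\sigma$ is finite and continuous on $Y_n$.

If (i) fails, we can choose $x^t\in A$ and finite sets $D_t\subseteq C_t$ with $\nu_{\theta,D_t}(x^t)>t$. Then $\sigma$ is unbounded on $A$, a contradiction. If (ii) fails, we can choose $\delta>0$, indices $r_1<r_2<\cdots$ and finite sets $D_t\subseteq C_t$ with $\nu_{\theta,D_t}(x^{r_t})>\delta$. Then $\sigma(x^r)$ does not tend to $0$, again a contradiction.
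\end{proof}

\section{Flows, circulations and a divergent Cauchy net}\label{sec:flows}

Consider the directed graph whose nodes are the vertices $\lambda\in\Lambda$, a source $o$ and a sink $\infty$, and whose edges are the vectors $u_b,v_b$. For a vertex $\lambda$, the edge $u_\lambda$ goes from $o$ to $\lambda$, and $v_\lambda$ goes from $\lambda$ to $\infty$. For a link $b=(\lambda,\mu,m)$, both $u_b$ and $v_b$ go from $\lambda$ to $\mu$.

A set $S$ of nodes determines on each plane $P_b$ a linear form $\partial_S$. Its value is $1$ on an edge entering $S$, $-1$ on an edge leaving $S$, and $0$ on any other edge. Note that $\partial_S(e_b)=0$ for every link $b$. For $x\in P$ we write $\partial_S(x)=\sum_b\partial_S(x_b)$ whenever this series converges absolutely. Put
$$
f_\lambda=\partial_{\{\lambda\}}\quad(\lambda\in\Lambda),\qquad g_n=\partial_{S_n},\ \text{ where }S_n=\{\infty\}\cup\{(k,j)\in\Lambda:k\le n\}.
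$$
For vertices and links alike,
\begin{equation}\label{cut}
g_n(u_b)\ne0\ \text{ implies }\ k_b\le n,\qquad g_n(v_b)\ne0\ \text{ implies }\ l_b>n.
\end{equation}

\begin{lemma}\label{functionals}
\begin{itemize}
\item[(i)] Each $f_\lambda$ is defined and continuous on $Y$.
\item[(ii)] Each $g_n$ is defined and continuous on $Y_n$.
\item[(iii)] If $x\in Y_n$ and $f_\lambda(x)=0$ for all $\lambda\in\Lambda$, then $g_n(x)=g_{n+1}(x)$.
\end{itemize}
\end{lemma}

\begin{proof}
All edges incident with $\lambda=(k,j)$ have rank at most $j$, so $f_\lambda$ vanishes on the $(n,j)$-small atoms for every $n$. By \eqref{cut}, $g_n$ vanishes on the $(n,n)$-small atoms. Now (i) and (ii) follow from items (ii) and (iii) of Lemma \ref{basic}.

(iii) On every plane we have $g_{n+1}-g_n=\sum_{j>n+1}f_{(n+1,j)}$. An edge $u_b$ incident with $(n+1,j)$ has rank at most $n+1$, and an edge $v_b$ incident with it has level at least $n+1$. Hence $|f_{(n+1,j)}(x_b)|\le|x_b|_{n,n+1}$ by Lemma \ref{basic}~(ii). Since the edges of one block are incident with at most two vertices,
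$$
\sum_b\sum_j|f_{(n+1,j)}(x_b)|\le2p_{n,n+1}(x)<\infty.
$$
Changing the order of summation, we get $g_{n+1}(x)-g_n(x)=\sum_jf_{(n+1,j)}(x)=0$.
\end{proof}

\begin{definition}\label{def:E}
The elements of the closed subspace $F=\{x\in Y:f_\lambda(x)=0\text{ for all }\lambda\in\Lambda\}$ of $Y$ are called {\em flows\/}. The {\em value\/} of a flow $x\in Y_n$ is $\val(x)=g_n(x)$; by Lemma \ref{functionals}~(iii) it does not depend on $n$. Flows of value $0$ are called {\em circulations\/}. The circulations lying in $Y_n$ form a closed subspace $E_n$ of $Y_n$, and we put
$$
E=\ind E_n.
$$
\end{definition}

\begin{remark}\label{regular:inherited}
The inclusion $E\to Y$ is continuous, so $E$ is an (LF)-space, and in case (B) an (LB)-space. Since $E\cap Y_n=E_n$ for all $n$, {\em if $Y$ is regular, then so is $E$\/}.
\end{remark}

For $\lambda\in\Lambda$, the path $z_\lambda=u_\lambda+v_\lambda$ is a flow of value $1$. For a link $b=(\lambda,\mu,m)$ put
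$$
c_b=u_\lambda+u_b-u_\mu,\qquad d_b=v_\lambda-v_b-v_\mu.
$$
The vectors $c_b$, $d_b$ and $e_b$ are finite cycles of the graph. Every $\partial_S$ vanishes on them, so they belong to $E_1$. They satisfy
\begin{equation}\label{three:terms}
z_\lambda-z_\mu=c_b+d_b+e_b.
\end{equation}

For an increasing function $\omega:\N\to\N$ let
$$
\Lambda_\omega=\{(k,j)\in\Lambda:k>\omega(1),\ j>\omega(k)\}.
$$
These sets form a base of a filter $\mathcal F$ on $\Lambda$. Call an element of $E_1$ {\em $\omega$-short\/} if, for some $n$, it is a sum of at most three vectors $\pm a$, where each $a$ is an $(n,\omega(n))$-small atom.

\begin{lemma}\label{nine}
If $\lambda,\mu\in\Lambda_\omega$, then $z_\lambda-z_\mu$ is a sum of at most nine $\omega$-short elements.
\end{lemma}

\begin{proof}
Let $\lambda=(k,j)$ and $\mu=(k',j')$, and take $J>\max(j,j')$. Consider the sequence of vertices
\begin{equation}\label{route}
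\lambda,\quad(k,J),\quad(k',J),\quad\mu.
\end{equation}
Two consecutive members either coincide or form, together with any $m$, a link $b$ such that $k_b>\omega(1)$ and $j_b>\omega(l_b)$. Choose $m>\omega(j_b)$. Then $c_b$, $d_b$ and $e_b$ are $\omega$-short, as witnessed by $n=1$, $n=l_b$ and $n=j_b$, respectively. It remains to apply \eqref{three:terms} at most three times.
\end{proof}

\begin{theorem}\label{incomplete}
Fix $\lambda_0\in\Lambda$. Along $\mathcal F$, the family $(z_{\lambda_0}-z_\lambda)_{\lambda\in\Lambda}$ is Cauchy in $E$ and converges in $Y$ to $z_{\lambda_0}\notin E$. In particular, $E$ is not complete.
\end{theorem}

\begin{proof}
Let $W$ be an absolutely convex neighbourhood of $0$ in $E$. Since $E_n$ is a topological subspace of $Y_n$, Lemma \ref{basic}~(i) provides an increasing function $\omega$ such that $W$ contains all $\omega$-short elements. By Lemma \ref{nine}, $z_\lambda-z_\mu\in9W$ for all $\lambda,\mu\in\Lambda_\omega$. So the family is Cauchy in $E$.

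If $\lambda=(k,j)\in\Lambda_\omega$, then $u_\lambda$ is $(1,\omega(1))$-small and $v_\lambda$ is $(k,\omega(k))$-small. By Lemma \ref{basic}~(i) again, $z_\lambda\to0$ in $Y$ along $\mathcal F$. As $Y$ is Hausdorff and $E\to Y$ is continuous, the only possible limit of our family in $E$ is $z_{\lambda_0}$. But $\val(z_{\lambda_0})=1$.
\end{proof}

\section{A reflexive (LF)-space which is not complete}\label{sec:LF}

In this section we are in case (F) of Definition \ref{def:cases}.

\begin{proposition}\label{Y:regular}
The space $Y$ is regular.
\end{proposition}

\begin{proof}
Let $A\subseteq Y$ be bounded. Say that $\theta$ is {\em controlled\/} on $C\subseteq B$ if $\nu_{\theta,C}$ is bounded on $A$. By Lemma \ref{hump}~(i) and Example \ref{admissible}, there are natural numbers $n_0$ and $t_1,t_2,\dots$ such that, for every $i\in\N$:
\begin{itemize}
\item[(a)] $\eta$ is controlled on $\{b:l_b>n_0\}$;
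\item[(b)] $\xi$ is controlled on $\{b:k_b\le i,\ j_b>t_i\}$;
\item[(c)] $\xi+\eta$ is controlled on $\{b:j_b\le i\}$;
\item[(d)] $\xi$ is controlled on $\{b:j_b\le i,\ m_b\le i\}$.
\end{itemize}
Put $n=\max(n_0,t_{n_0})$ and fix $i\ge n$. It suffices to show that $p_{n,i}$ is bounded on $A$.

Call $C\subseteq B$ {\em good\/} if $\sup_{x\in A}\sum_{b\in C}H_b^2|x_b|_{n,i}^2<\infty$. We have to cover $B$ by finitely many good sets. Since $|y|_{n,i}\le|\xi(y)|+|\eta(y)|$, a set on which two of the forms $\xi,\eta,\xi+\eta$ are controlled is good. Moreover, for $y\in P_b$,
\begin{equation}\label{one:form}
|y|_{n,i}\le
\begin{cases}
|\eta(y)|&\text{if $u_b$ is $(n,i)$-small},\\
|\xi(y)|&\text{if $v_b$ is $(n,i)$-small},\\
|(\xi+\eta)(y)|&\text{if $b$ is a link and $e_b$ is $(n,i)$-small}.
\end{cases}
\end{equation}

{\em Blocks with $j_b\le n$.\/} Here $\xi+\eta$ is controlled by (c). The blocks with $m_b>i$ form a good set by \eqref{one:form}, because their atoms $e_b$ are $(n,i)$-small. On the blocks with $m_b\le i$, the form $\xi$ is controlled as well, by (d).

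{\em Blocks with $j_b>n$ and $l_b\le n_0$.\/} Here $k_b\le n_0$ and $j_b>t_{n_0}$, so $\xi$ is controlled by (b). The blocks with $j_b>i$ form a good set by \eqref{one:form}, because their atoms $v_b$ are $(n,i)$-small. On the blocks with $j_b\le i$, the form $\xi+\eta$ is controlled as well, by (c).

{\em Blocks with $l_b>n_0$.\/} Here $\eta$ is controlled by (a). The blocks with $k_b>i$ form a good set by \eqref{one:form}, because their atoms $u_b$ are $(n,i)$-small. On the blocks with $k_b\le i$ and $j_b>t_i$, the form $\xi$ is controlled as well, by (b). On the blocks with $j_b\le t_i$, the form $\xi+\eta$ is controlled as well, by (c).

These seven good sets cover $B$.
\end{proof}

\begin{theorem}\label{main:LF}
There exists a reflexive, and hence quasi-complete and regular, (LF)-space which is not complete. Its steps are isomorphic to closed subspaces of the direct product $\ell_2^{\N}$.
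\end{theorem}

\begin{proof}
We take $E$ from Definition \ref{def:E}. It is not complete by Theorem \ref{incomplete}, and it is regular by Proposition \ref{Y:regular} and Remark \ref{regular:inherited}.

Every seminorm on a plane is within a factor $2$ of a seminorm given by a quadratic form. Hence each $p_{n,i}$ is equivalent to a Hilbertian seminorm. The finitely supported vectors are dense in $Y_n$, so $Y_n$ is separable. Thus the Fr\'echet space $Y_n$ and its closed subspace $E_n$ are isomorphic to closed subspaces of $\ell_2^\N$.

A bounded subset of $E$ is bounded in some $E_n$. By Fact \ref{fact:reflexive} it is relatively weakly compact in $E_n$, and therefore in $E$. Since $E$ is barrelled, the same fact shows that $E$ is reflexive and quasi-complete.
\end{proof}

\begin{remark}
The steps in Theorem \ref{main:LF} cannot be Banach spaces, by Fact \ref{fact:DF}. They cannot be Montel spaces either, by the theorem of Wengenroth \cite{Wen} quoted in the introduction.
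\end{remark}

\section{A sequentially complete (LB)-space which is not complete}\label{sec:LB}

We begin with a completeness criterion of a standard kind, which will also serve in the next section. For finite-dimensional spaces $Z_b$ it is a special case of Mujica's theorem \cite{Muj}.

\begin{lemma}\label{l1:sums}
Let $(Z_b)$ be a countable family of Banach spaces. Suppose that each $Z_b$ carries lower semicontinuous norms $|\cdot|_n$, $n\in\N$, which may take the value $\infty$, such that:
\begin{itemize}
\item[(a)] for fixed $b$, every $|\cdot|_n$ dominates a positive multiple of the norm of $Z_b$, and is equivalent to that norm when $n$ is large;
\item[(b)] $|\cdot|_{n+1}\le\gamma_n|\cdot|_n$ with constants $\gamma_n$ independent of $b$.
\end{itemize}
Let $X_n=\{x\in\prod_bZ_b:\|x\|_n=\sum_b|x_b|_n<\infty\}$. Then $X=\ind X_n$ is a regular and complete (LB)-space.
\end{lemma}

\begin{proof}
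The space $X_n$ embeds continuously in $\Pi=\prod_bZ_b$, and $\|\cdot\|_n$ is lower semicontinuous on $\Pi$. Hence $X_n$ is a Banach space, $X$ is Hausdorff, and the closed balls of $X_n$ are closed in $\Pi$ and in $X$. By Fact \ref{fact:DF}, $X$ is regular.

Let $p$ be a continuous seminorm on $X$, say $p\le M_n\|\cdot\|_n$ on $X_n$. Put $\tilde p(x)=\sum_bp(x_b)$. Then $p\le\tilde p\le M_n\|\cdot\|_n$ on $X_n$, so the seminorms $\tilde p$ generate the topology of $X$. By (a), $p$ is continuous on each $Z_b$, so $\tilde p$ is lower semicontinuous on $\Pi$.

A bounded Cauchy net $(x^\alpha)$ in $X$ lies in a closed ball of some $X_n$, and it converges in $\Pi$ to a point $x$ of this ball. Since $\tilde p(x^\alpha-x)\le\liminf_\beta\tilde p(x^\alpha-x^\beta)$, it converges to $x$ in $X$. Thus $X$ is quasi-complete, and it is complete by Fact \ref{fact:DF}.
\end{proof}

For the rest of this section we are in case (B) of Definition \ref{def:cases}. By Lemma \ref{l1:sums}, the space $Y$ is regular and complete. For every link $b=(\lambda,\mu,m)$ and every $n$, the definition of $w_n$ gives
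\begin{equation}\label{weights}
w_n(u_\lambda),\,w_n(u_\mu)\le w_n(u_b),\qquad w_n(v_\lambda),\,w_n(v_\mu)\le w_n(v_b),
\end{equation}
and therefore
\begin{equation}\label{cycle:norms}
\|c_b\|_n\le3w_n(u_b),\qquad\|d_b\|_n\le3w_n(v_b),\qquad\|e_b\|_n\le w_n(e_b).
\end{equation}
Note also that $1/n\le\|z_\lambda\|_n\le2$ for all $\lambda\in\Lambda$.

\begin{lemma}\label{dense}
The vectors $c_b,d_b,e_b$ $(b\in L)$ and $z_\lambda-z_\mu$ $(\lambda,\mu\in\Lambda)$ span a dense subspace of each $E_n$.
\end{lemma}

\begin{proof}
Write $x\in E_n$ as a series $\sum_at_aa$ over all atoms with $\sum_a|t_a|w_n(a)<\infty$. By \eqref{cycle:norms}, the series $\sum_{b\in L}(t_{u_b}c_b-t_{v_b}d_b+t_{e_b}e_b)$ converges absolutely in $E_n$. Subtracting its sum from $x$, we obtain $x'\in E_n$ with $x'_b=0$ for all links $b$. The equations $f_\lambda(x')=0$ show that $x'=\sum_\lambda s_\lambda z_\lambda$ for some scalars $s_\lambda$. Here $\sum_\lambda|s_\lambda|\le n\|x'\|_n<\infty$ and $\sum_\lambda s_\lambda=\val(x')=0$. Hence, for any fixed $\lambda_0$, we have $x'=\sum_\lambda s_\lambda(z_\lambda-z_{\lambda_0})$ with absolute convergence in $E_n$.
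\end{proof}

\begin{proposition}\label{subspace}
The inclusion $E\to Y$ is a topological embedding.
\end{proposition}

\begin{proof}
Every continuous seminorm on $E$ has the form $\|T(\cdot)\|$ for a continuous linear map $T$ from $E$ to a Banach space $Z$. So it suffices to extend such a map to a continuous linear map $\hat T:Y\to Z$. Choose $0<M_1\le M_2\le\cdots$ with $\|Tx\|\le M_n\|x\|_n$ for $x\in E_n$.

If $b=(\lambda,\mu,m)$ is a link, then \eqref{three:terms} and \eqref{cycle:norms} give
$$
\|T(z_\lambda-z_\mu)\|\le3M_1/k_b+3M_{l_b}/j_b+M_{j_b}/m.
$$
The last term can be dropped, as $m$ is arbitrary. Now let $\lambda=(k,j)$ and $\mu=(k',j')$ be any vertices. Applying this estimate along \eqref{route} and letting $J\to\infty$, we get
$$
\|T(z_\lambda-z_\mu)\|\le9M_1/\min(k,k')+3M_k/j+3M_{k'}/j'.
$$
By Theorem \ref{incomplete}, $T(z_\lambda-z_\mu)$ has a limit $y_\lambda\in Z$ as $\mu$ runs along $\mathcal F$. Along this filter $k'\to\infty$ and $M_{k'}/j'\to0$. Consequently,
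\begin{equation}\label{y:lambda}
\|y_\lambda\|\le9M_1/k+3M_k/j,\qquad\|y_\lambda\|\le4M_1,\qquad y_\lambda-y_\mu=T(z_\lambda-z_\mu).
\end{equation}

If $M_k/j\le M_1/k$, put $\hat Tu_\lambda=y_\lambda$ and $\hat Tv_\lambda=0$; in this case $\|y_\lambda\|\le12M_1/k$. Otherwise put $\hat Tu_\lambda=0$ and $\hat Tv_\lambda=y_\lambda$; in this case $\|y_\lambda\|\le\min(12M_k/j,\,4M_1)$. Either way, $\|\hat Ta\|\le12M_nw_n(a)$ for both atoms $a$ of $\lambda$ and all $n$.

For a link $b=(\lambda,\mu,m)$ put
$$
\hat Tu_b=Tc_b-\hat Tu_\lambda+\hat Tu_\mu,\qquad\hat Tv_b=\hat Tv_\lambda-\hat Tv_\mu-Td_b.
$$
This defines $\hat T$ on the finitely supported vectors. It agrees with $T$ on all $c_b$ and $d_b$, on all $z_\lambda-z_\mu$ by \eqref{y:lambda}, and hence on all $e_b$ by \eqref{three:terms}. From \eqref{weights} and \eqref{cycle:norms} we get $\|\hat Ta\|\le27M_nw_n(a)$ for all atoms $a$ and all $n$. By \eqref{on:atoms}, the formula $\hat Tx=\sum_b\hat Tx_b$ defines a linear map on $Y$ which is bounded on every $Y_n$. It extends $T$ by Lemma \ref{dense}.
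\end{proof}

\begin{proposition}\label{seq:cont}
The functional $\val$ is sequentially continuous on the subspace $F$ of $Y$.
\end{proposition}

\begin{proof}
Let $(x^r)$ be a null sequence in $F$ and let $\varepsilon>0$. By the regularity of $Y$, Lemma \ref{hump}~(ii) and Example \ref{admissible}~(a), there is $n$ such that all $x^r$ lie in $Y_n$ and
$$
\limsup_r\sum_{l_b>n}|\eta(x^r_b)|<\varepsilon.
$$
By the same lemma and Example \ref{admissible}~(b), there is $t$ such that
$$
\limsup_r\sum_{k_b\le n,\ j_b>t}|\xi(x^r_b)|<\varepsilon.
$$
In a block with $j_b\le t$, the only atom that can have rank greater than $t$ is $e_b$, and $g_n(e_b)=0$. By Lemma \ref{basic}, the seminorm $q(x)=\sum_{j_b\le t}|g_n(x_b)|$ satisfies $q\le p_{n',t}$ for every $n'\in\N$. So $q$ is continuous on $Y$, and $q(x^r)\to0$. Finally, \eqref{cut} yields
$$
|\val(x^r)|=|g_n(x^r)|\le q(x^r)+\sum_{k_b\le n,\ j_b>t}|\xi(x^r_b)|+\sum_{l_b>n}|\eta(x^r_b)|.
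$$
Hence $\limsup_r|\val(x^r)|\le2\varepsilon$.
\end{proof}

\begin{theorem}\label{main:LB}
There exists a sequentially complete, and hence regular, (LB)-space which is not complete. It has codimension one in its completion, and its steps are isomorphic to closed subspaces of $\ell_1$. Its completion is not bornological, and so is not an (LF)-space.
\end{theorem}

\begin{proof}
The space $F$ is complete, being closed in $Y$. By Proposition \ref{subspace}, the hyperplane $E=\ker\val$ is a topological subspace of $F$, and by Theorem \ref{incomplete} it is dense in $F$. Thus $F$ is the completion of $E$. By Proposition \ref{seq:cont}, $E$ is sequentially closed in $F$, so it is sequentially complete.

Since $Y$ is regular and $\val=g_n$ on $F\cap Y_n$, the functional $\val$ is bounded on the bounded subsets of $F$. It is discontinuous, because it is non-zero and has dense kernel. So $F$ is not bornological. Finally, $Y_n$ is an $\ell_1$-sum of countably many normed planes, and so is isomorphic to $\ell_1$.
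\end{proof}

\section{Spaces of vector-valued continuous functions}\label{sec:CK}

A decomposition into three terms, like \eqref{three:terms}, also solves Problem \ref{completion:problem}~(ii). Of the preceding results, this section uses only Lemma \ref{l1:sums}, except in Corollary \ref{no:reversal}.

For a real sequence $\alpha$ let $\|\alpha\|=\sum_t|\alpha(t)|\in[0,\infty]$, and for $\alpha\in\ell_1$ let $\Sigma\alpha=\sum_t\alpha(t)$. For $m\in\N$ let $Z_m$ be the Banach space of tuples $y=(\rho;\alpha_1,\beta_1,\dots,\alpha_m,\beta_m)$, where $\rho\in\R$ and $\alpha_k,\beta_k$ are real sequences, for which the norm
$$
\|y\|_{Z_m}=|\rho|+\sum_{k\le m}\Bigl(\|\alpha_k\|+\sum_t\frac{|\beta_k(t)|}{t}\Bigr)
$$
is finite. For $n\ge m$ put $|y|_n=\|y\|_{Z_m}$. For $n<m$ put
\begin{equation}\label{Z:norm}
|y|_n=\Bigl|\rho+\sum_{k\le n}\Sigma\alpha_k\Bigr|+\sum_{k\le n}\Bigl(\|\alpha_k-\beta_k\|+\frac{\|\alpha_k\|}{m}\Bigr)+\sum_{n<k\le m}\Bigl(\frac{\|\alpha_k\|}{k}+\|\beta_k\|\Bigr).
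\end{equation}
All terms of \eqref{Z:norm} are lower semicontinuous on $Z_m$. For fixed $m$, a bound on \eqref{Z:norm} bounds first the $\|\alpha_k\|$, then the $\|\beta_k\|$, and then $|\rho|$. This verifies condition (a) of Lemma \ref{l1:sums}. If $m>n+1$, then
$$
|y|_{n+1}\le|y|_n+3\|\alpha_{n+1}\|\le(3n+4)|y|_n.
$$
If $m\le n$, the two norms coincide, and the single value $m=n+1$ is covered by (a). So condition (b) holds too. Let $X=\ind X_n$ be the regular and complete (LB)-space that Lemma \ref{l1:sums} produces from the spaces $Z_m$.

For $y\in Z_m$ with all $\beta_k\in\ell_1$, put $\psi_m(y)=\rho+\sum_{k\le m}\Sigma\beta_k$. If $n<m$, then
$$
\psi_m(y)=\Bigl(\rho+\sum_{k\le n}\Sigma\alpha_k\Bigr)+\sum_{k\le n}\Sigma(\beta_k-\alpha_k)+\sum_{n<k\le m}\Sigma\beta_k,
$$
so $|\psi_m(y)|\le|y|_n$. We apply $\psi_m$ to elements of $X$ through their $m$th coordinate. Thus
\begin{equation}\label{psi}
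\psi_m(x)\text{ is defined and }|\psi_m(x)|\le\|x\|_n\quad\text{whenever }x\in X_n\text{ and }n<m.
\end{equation}
Let $x^m=(1;0,\dots,0)\in Z_m\subseteq X$. Then $\psi_m(x^m)=1$.

\begin{lemma}\label{null}
For $2\le k<m$ and $t\in\N$ there are $c,d,e\in X_1$ such that
$$
x^m=c+d+e,\qquad\|c\|_1=1/k,\qquad\|d\|_k=1/m,\qquad\|e\|_n=1/t\ \text{ for all }n\ge m.
$$
Moreover, $x^m\to0$ in $X$.
\end{lemma}

\begin{proof}
Let $\delta_t$ be the $t$th unit sequence. We define $c,d,e\in Z_m$ by listing their non-zero entries. For $c$ this is $\alpha_k=\delta_t$. For $d$ they are $\rho=1$ and $\alpha_k=\beta_k=-\delta_t$. For $e$ it is $\beta_k=\delta_t$. The norms are read off from the definitions.

Let $W$ be an absolutely convex neighbourhood of $0$ in $X$. For each $n$ it contains a closed ball of $X_n$ about $0$ of some radius $\varepsilon_n>0$. Fix $k\ge2$ with $1/k\le\varepsilon_1$. For every $m>\max(k,1/\varepsilon_k)$ we can take $t\ge1/\varepsilon_m$ and conclude that $x^m\in3W$.
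\end{proof}

Fix a free ultrafilter $\mathcal U$ on $\N$. A bounded sequence $(y^m)$ in $X$ is bounded in some $X_n$. By \eqref{psi}, the formula
$$
\Psi\bigl((y^m)\bigr)=\lim_{m\to\mathcal U}\psi_m(y^m)
$$
defines a linear functional on the space of bounded sequences in $X$, and
\begin{equation}\label{Psi}
\bigl|\Psi\bigl((y^m)\bigr)\bigr|\le\sup_m\|y^m\|_n\quad\text{for every }n.
\end{equation}
This functional vanishes on finitely supported sequences, while $\Psi((x^m))=1$.

\begin{theorem}\label{main:CK}
There exists a complete (LB)-space $X$ such that $C(K,X)$ is not bornological for any infinite compact Hausdorff space $K$.
\end{theorem}

\begin{proof}
Let $X$ be as above. Choose pairwise disjoint open sets $O_m\subseteq K$, points $s_m\in O_m$ and continuous functions $h_m:K\to[0,1]$ which vanish outside $O_m$ and satisfy $h_m(s_m)=1$. For $f\in C(K,X)$ put $\Phi(f)=\Psi((f(s_m))_m)$.

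The members of a bounded subset of $C(K,X)$ take their values in one bounded subset of $X$, and so in one ball of some $X_n$. By \eqref{Psi}, $\Phi$ is bounded on bounded sets. By Lemma \ref{null}, the series $\sum_mh_mx^m$ converges uniformly to some $f\in C(K,X)$. The functional $\Phi$ vanishes on its partial sums, but $\Phi(f)=1$. Hence $\Phi$ is discontinuous.
\end{proof}

\begin{theorem}\label{not:seq}
There exists a regular (LB)-space which is not sequentially complete.
\end{theorem}

\begin{proof}
Let $G_n$ be the kernel of $\Psi$ in $\ell_\infty(X_n)$. It is a Banach space by \eqref{Psi}. The space $G=\ind G_n$ embeds continuously in the space of bounded sequences in $X$ with the topology of uniform convergence, so it is Hausdorff. Since $X$ is regular, a bounded subset of $G$ is bounded in some $\ell_\infty(X_n)$, and thus in $G_n$. So $G$ is regular.

Let $s^r=(x^1,\dots,x^r,0,0,\dots)\in G_1$. Suppose that $2\le k\le r<r'$ and $t\in\N$. By Lemma \ref{null}, $s^{r'}-s^r$ is a sum of three finitely supported sequences, whose norms are at most $1/k$ in $G_1$, at most $1/r$ in $G_k$, and at most $1/t$ in $G_{r'}$, respectively. Given a neighbourhood of $0$, we choose first $k$, then a lower bound for $r$, and finally $t$ depending on $r'$. This shows that $(s^r)$ is a Cauchy sequence in $G$. Its only possible limit is the sequence $(x^m)$, which is not in $G$ because $\Psi((x^m))=1$.
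\end{proof}

Theorems \ref{main:LF}, \ref{main:LB} and \ref{not:seq}, together with Fact \ref{fact:DF}, determine all relations between the four properties in \eqref{chain}.

\begin{corollary}\label{no:reversal}
For (LF)-spaces, none of the implications in \eqref{chain} can be reversed. For (LB)-spaces, the first can be reversed and the other two cannot.
\end{corollary}

\section{Absolutely summable sets in linear groups}\label{sec:groups}

Our last theorem answers \cite[Question 6.6]{DSS} negatively within the class of groups that corresponds to (LF)-spaces.

\begin{theorem}\label{main:group}
There exists a Hausdorff linear group $\Gamma$ such that:
\begin{itemize}
\item[(i)] $\Gamma$ is a quotient of a countable direct sum, with the box topology, of Polish linear groups;
\item[(ii)] every absolutely Cauchy summable subset of $\Gamma$ is absolutely summable;
\item[(iii)] $\Gamma$ is not complete.
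\end{itemize}
\end{theorem}

\begin{proof}
We work in case (F). Let $\Gamma$ be the group of all $x\in E$ whose coordinates $\xi(x_b)$ and $\eta(x_b)$ are integers. Put $\Gamma_n=\Gamma\cap E_n$ and $\Gamma_{n,i}=\{x\in\Gamma_n:p_{n,i}(x)=0\}$. As a base at $0$ for $\Gamma$ we take the subgroups $\sum_n\Gamma_{n,\omega(n)}$, where $\omega:\N\to\N$ is increasing. A convex neighbourhood of $0$ in $E$ contains, for some $\omega$, all the subspaces $\{x\in E_n:p_{n,\omega(n)}(x)=0\}$, and hence their sum. So the inclusion $\Gamma\to E$ is continuous, and $\Gamma$ is Hausdorff.

Suppose that an integer vector $y\in P_b$ is not in the span of the $(n,i)$-small atoms of $b$. Then one of the forms $\xi,\eta,\xi+\eta$ vanishes on these atoms but not on $y$. By Lemma \ref{basic}~(ii), it follows that
\begin{equation}\label{gap}
|y|_{n,i}=0\quad\text{or}\quad|y|_{n,i}\ge1\qquad\text{for every integer vector }y\in P_b.
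\end{equation}

(i) The group $\Gamma_n$ is closed in the separable Fr\'echet space $E_n$, so it is Polish. By \eqref{gap}, the subgroups $\Gamma_{n,i}$ are open in $\Gamma_n$ and form a base at $0$. By the definition of the topology of $\Gamma$, addition $\bigoplus_n\Gamma_n\to\Gamma$ is a quotient map.

(ii) Let $A\subseteq\Gamma$ be absolutely Cauchy summable, and let $(t_a)_{a\in A}$ be integers. The finite partial sums $s_D=\sum_{a\in D}t_aa$ form a Cauchy net. For each neighbourhood $W$ of $0$ in $E$ they lie in finitely many translates of $W$, so they form a bounded set. As $E$ is quasi-complete, the net converges in $E$ to some $x$. Each coordinate of $s_D$ is eventually constant, so $x\in\Gamma$.

By regularity, the differences $x-s_D$ are bounded in some $E_n$. Fix $i$ and let $M$ bound $p_{n,i}(x-s_D)$ for all $D$. By \eqref{gap}, $|(x-s_D)_b|_{n,i}=0$ whenever $H_b>M$. Only finitely many blocks have $H_b\le M$, and on these $x-s_D$ eventually vanishes. Hence $x-s_D\in\Gamma_{n,i}$ for all sufficiently large $D$. This shows that $s_D\to x$ in $\Gamma$.

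(iii) By Lemma \ref{nine}, $z_\lambda-z_\mu\in\sum_n\Gamma_{n,\omega(n)}$ whenever $\lambda,\mu\in\Lambda_\omega$. Thus the family from Theorem \ref{incomplete} is Cauchy in $\Gamma$. It has no limit even in $E$.
\end{proof}

\end{document}
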